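\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\G}{\widehat{G}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bchi}{\boldsymbol{\chi}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\rank}{rank}

\begin{document}
\title{Toroidal moments of Dirichlet $L$-functions in higher rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

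\begin{abstract}
Fouvry, Kowalski and Michel asked for the average of $L(1/2,\chi_1)\cdots L(1/2,\chi_k)$ over a coset of an algebraic group of $k$-tuples of characters modulo a prime. We give an unconditional asymptotic formula for generic groups of dimension $d\geq 2$ with $k\leq 4d-3$, and for many others. The main input is a power-saving bound for the Gowers $U^4$-norm of the central value, after a short Dirichlet polynomial has been removed. We also obtain simultaneous non-vanishing with positive proportion along every linear pattern of complexity at most three.
\end{abstract}
\maketitle

\section{Introduction}
Moments are the main source of information on how central values of $L$-functions vary in a family. For Dirichlet $L$-functions to a large prime modulus $q$, the second moment goes back to Paley \cite{Paley}. The fourth moment was evaluated by Heath-Brown \cite{HB}, and with a power saving by Young \cite{Young}. No Lindel\"of-strength bound is known for a higher moment. In this paper we study moments in which several characters vary at once, subject to multiplicative relations. For generic relations we evaluate these moments in almost the whole range where the fourth moment provides a Lindel\"of-strength upper bound.

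\subsection{Toroidal families}
Let $G=(\Z/q\Z)^\times$ and let $\G$ be its group of characters. For an integer matrix $A=(A_{ij})$ with $k$ columns, put
$$\widehat{H}_A(q)=\Big\{(\chi_1,\ldots,\chi_k)\in \G^k:\ \prod_{j}\chi_j^{A_{ij}}=1\text{ for all }i\Big\}.$$
Fouvry, Kowalski and Michel call this a \emph{toroidal family}. In \cite[Section 2, (1) and (2)]{FKM} they pose the problem of evaluating
\begin{equation}\label{eq:problem}
\sum_{(\chi_j)\in \widehat{H}_A(q)}\ \prod_{j=1}^k L(1/2,\psi_j\chi_j)
\end{equation}
as $q\to\infty$, where $\psi_1,\ldots,\psi_k$ are arbitrary characters modulo $q$.

Most work on this problem concerns families of dimension one. The average of $L(1/2,\chi^a)L(1/2,\chi^b)$ is computed in \cite{FKM}, and a twisted cubic moment in \cite{Zach}. Fouvry, Kowalski, Michel and Sawin \cite{FKMS} study cubic moments with general exponents, for which their asymptotic formula rests on a conjecture about monomial congruences. In higher dimension, Nordentoft \cite{Nord} evaluated \eqref{eq:problem} for the family $\chi_1\cdots\chi_k=1$, and Bettin \cite{Bettin} evaluated the moment of $\prod_j|L(1/2,\chi_j)|^2$ over that family. As far as we know, no family of dimension at least two has been treated that is not built from these examples.

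It is convenient to parametrize the family. For $\bchi=(\chi_1,\ldots,\chi_d)\in\G^d$ and $a\in\Z^d$ write $\bchi^a=\prod_l\chi_l^{a(l)}$. Given a system of vectors $\ba=(a_1,\ldots,a_k)$ in $\Z^d$ and functions $f_j:\G\to\C$, put
\begin{equation}\label{eq:T}
T_\ba(f_1,\ldots,f_k)=\frac{1}{(q-1)^d}\sum_{\bchi\in\G^d}\ \prod_{j=1}^k f_j(\bchi^{a_j}).
\end{equation}
Let the $a_j$ be the rows of a matrix whose columns form a basis of the integer kernel of $A$. By the Smith normal form, $\widehat{H}_A(q)$ is then a union of $O_A(1)$ cosets of the group of tuples $(\bchi^{a_1},\ldots,\bchi^{a_k})$. So it is enough to evaluate \eqref{eq:T} for $f_j(\chi)=L(1/2,\psi_j\chi)$, uniformly in the $\psi_j$.

\subsection{Central values and Gowers norms}
We regard $\chi\mapsto L(1/2,\chi)$ as a function on the finite abelian group $\G$. When there is a single relation, Fourier inversion turns \eqref{eq:T} into one sum over $G$ of a product of Fourier transforms. These are essentially values of the Hurwitz zeta function, which is how the moments in \cite{Nord} are computed. With many relations, the size of the Fourier coefficients no longer controls \eqref{eq:T}, and one needs the higher uniformity norms $U^s$ of Gowers \cite{Gowers}.

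Following Green and Tao \cite{GT}, we say that $\ba$ has \emph{complexity at most $s$} if, for each $i$, the vectors $a_j$ with $j\neq i$ can be divided into $s+1$ classes (possibly empty), none of which contains $a_i$ in its $\Q$-span. Such a system is controlled by the $U^{s+1}$-norm.

The $U^4$-norm of the central value is itself a moment of sixteen $L$-functions in five parameters. The approximate functional equation leads to sixteen variables of size $q^{1/2}$ and five congruences. H\"older's inequality and the fourth moment give the bound $q^\eps$, and the task is to save a power of $q$. For the first sum in the approximate functional equation we differentiate once and pass to the Fourier side. The question then becomes whether the numerator of a fraction modulo $q$ can behave like a quadratic function of that fraction. We show that it cannot (Lemma \ref{lem:cubes}). For the dual sum we use that derivatives of Gau{\ss} sums are too close to orthogonal to correlate with a space of dimension much smaller than $q$ (Proposition \ref{prop:dual}).

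\subsection{Statement of results}
Throughout, $q$ is a prime. For $I\subset\{1,\ldots,k\}$, let $\rank(I)$ be the dimension of the span of $\{a_j:j\in I\}$. For characters $\psi_1,\ldots,\psi_k$ modulo $q$, the expected main term is
\begin{equation}\label{eq:main}
\mathfrak{S}_\ba(\psi_1,\ldots,\psi_k)=\sum_{\substack{n_1,\ldots,n_k\geq 1\\ \prod_j n_j^{a_j(l)}=1\ (1\leq l\leq d)}}\frac{\psi_1(n_1)\cdots\psi_k(n_k)}{(n_1\cdots n_k)^{1/2}}.
\end{equation}

\begin{thm}\label{thm:moment}
Assume that $\ba$ has complexity at most $3$, and that $|I|<4\rank(I)$ for every non-empty $I\subset\{1,\ldots,k\}$. Then \eqref{eq:main} converges absolutely, and there is $\delta=\delta(\ba)>0$ such that
$$\frac{1}{(q-1)^d}\sum_{\bchi\in\G^d}\ \prod_{j=1}^kL(1/2,\psi_j\bchi^{a_j})=\mathfrak{S}_\ba(\psi_1,\ldots,\psi_k)+O_\ba(q^{-\delta}),$$
uniformly in the characters $\psi_1,\ldots,\psi_k$ modulo $q$.
\end{thm}

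Call $\ba$ \emph{generic} if any $d$ or fewer of the $a_j$ are linearly independent.

\begin{cor}\label{cor:generic}
The formula of Theorem \ref{thm:moment} holds for every generic system with $d\geq 2$ and $k\leq 4d-3$.
\end{cor}

Thus the codimension $k-d$ may be as large as $3(k-1)/4$. The average of $L(1/2,\chi_1^a)L(1/2,\chi_2^b)L(1/2,\chi_1^c\chi_2^e)$ with $abce\neq0$, proposed in \cite[Section 2]{FKM}, is a case with $d=2$ and $k=3$. In two parameters we can take five $L$-functions; for example
\begin{equation}\label{eq:5AP}
\frac{1}{(q-1)^2}\sum_{\chi,\rho\in\G}\ \prod_{j=0}^4L(1/2,\psi_j\chi\rho^j)=1+O(q^{-\delta}).
\end{equation}
Theorem \ref{thm:moment} also covers non-generic systems, such as $\prod_{1\leq i<j\leq n}L(1/2,\chi_i\overline{\chi_j})$ for $n\leq 7$.

For non-vanishing, the condition on ranks is not needed.

\begin{thm}\label{thm:nonvan}
Assume that $\ba$ has complexity at most $3$. Then for all primes $q\geq q_0(\ba)$ and all characters $\psi_1,\ldots,\psi_k$ modulo $q$,
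$$\#\{\bchi\in\G^d:\ L(1/2,\psi_1\bchi^{a_1})\cdots L(1/2,\psi_k\bchi^{a_k})\neq 0\}\gg_\ba q^d.$$
\end{thm}

In particular the product in \eqref{eq:5AP} is non-zero for a positive proportion of pairs $(\chi,\rho)$. This may be compared with the results for three $L$-functions in \cite{Zach,FKMS} and for four in \cite{BFM}, which concern one-parameter families. Iwaniec and Sarnak \cite{IS} showed that $L(1/2,\chi)\neq0$ for at least $1/3-o(1)$ of the characters. A union bound for five factors would need a proportion above $4/5$. Szemer\'edi's theorem does not help either, since the twists are arbitrary.

Both theorems follow from the next estimate. Write $L(\chi)=L(1/2,\chi)$ and
$$S_X(\chi)=\sum_{n\leq X}\frac{\chi(n)}{n^{1/2}}.$$

\begin{thm}\label{thm:U4}
For $1\leq X\leq q^{1/5}$ we have
$$\|L-S_X\|_{U^4(\G)}\ll X^{-1/3500}+q^{-10^{-6}}.$$
\end{thm}

\begin{remark}
We do not evaluate \eqref{eq:problem} for all $A$. The general problem contains the sixth moment, and our theorems say nothing about one-dimensional families with $k\geq2$. For generic systems the fourth moment bounds the average of the absolute value by $q^\eps$ when $k\leq 4d$, so Corollary \ref{cor:generic} stops three factors short of that limit. The $U^5$-norm is a moment of $32$ values in six parameters, which lies beyond it. The numerical exponents have not been optimized.
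\end{remark}

\section{Basic properties of Gowers norms on the character group}
We may assume that $q$ is large. The symbol $\E$ denotes a normalized average, over $\G$ unless stated otherwise. The norms $\|\cdot\|_p$ and the inner product on functions on $\G$ are taken with respect to $\E$. Implied constants may depend on $\eps$ and $\ba$.

For $f:\G\to\C$ we write
$$f(\chi)=\sum_{x\in G}\widehat f(x)\chi(x),\qquad \widehat f(x)=\E_\chi f(\chi)\overline{\chi}(x),\qquad \Delta_\rho f(\chi)=f(\chi\rho)\overline{f(\chi)}.$$
The Gowers norms are defined by
$$\|f\|_{U^s}^{2^s}=\E_{\rho_1,\ldots,\rho_s}\E_\chi\,\Delta_{\rho_1}\cdots\Delta_{\rho_s}f(\chi).$$
For $s\geq2$ these are norms \cite{Gowers}, bounded by $\|f\|_\infty$. They are invariant under translation, and under multiplication by $\chi\mapsto\chi(x)$ for $x\in G$. Moreover $\|f\|_{U^2}^4=\sum_x|\widehat f(x)|^4$.

The following facts are known; see \cite{ET,Niepel}. We write $\mathcal{C}$ for complex conjugation, and $y^\omega=y_1^{\omega_1}y_2^{\omega_2}y_3^{\omega_3}$.

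\begin{lemma}\label{lem:U3}
We have $\|f\|_{U^3}\leq\|f\|_2$ and
\begin{equation}\label{eq:selfdual}
\|f\|_{U^3}^8=\sum_{x,y_1,y_2,y_3\in G}\ \prod_{\omega\in\{0,1\}^3}\mathcal{C}^{|\omega|}\widehat f(xy^\omega).
\end{equation}
\end{lemma}
\begin{proof}
Put $W(\rho,y)=\widehat{\Delta_\rho f}(y)=\sum_x\widehat f(xy)\overline{\widehat f(x)}\rho(xy)$. Then $\|f\|_{U^3}^8=\E_\rho\sum_y|W(\rho,y)|^4$, and orthogonality in $\rho$ gives \eqref{eq:selfdual}. The inequality follows from $|W(\rho,y)|\leq\|f\|_2^2$ and $\E_\rho\sum_y|W(\rho,y)|^2=\|f\|_2^4$.
\end{proof}

By the divisor bound, for fixed $j$ and $N<q$,
\begin{equation}\label{eq:count}
\#\{n_1,\ldots,n_{2j}\leq N:\ n_1\cdots n_j\equiv n_{j+1}\cdots n_{2j}\bmod q\}\ll N^{j+\eps}(1+N^j/q).
\end{equation}
Similarly, if $|b_n|\leq1$ and $N\leq q^{1/2}$, then
\begin{equation}\label{eq:L4poly}
\Big\|\sum_{n\leq N}b_nn^{-1/2}\chi(n)\Big\|_4\ll N^\eps.
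\end{equation}
We will also use the fourth moment bound \cite{HB}
\begin{equation}\label{eq:L4}
\|L\|_4\ll q^\eps.
\end{equation}
The principal character causes no difficulty here, as its central value is $O(1)$.

\subsection{Two multilinear inequalities}
The first is the generalized von Neumann inequality of \cite{Gowers,GT}. We include the proof because $\G$ has small torsion, and because we need it with $f_i$ unbounded.

\begin{lemma}\label{lem:vN}
If $\ba$ has complexity at most $3$, then for every $i$,
$$|T_\ba(f_1,\ldots,f_k)|\ll\|f_i\|_{U^4}\prod_{j\neq i}\|f_j\|_\infty.$$
\end{lemma}
\begin{proof}
We may assume $|f_j|\leq1$ for $j\neq i$. Let $C_1,\ldots,C_4$ be the classes attached to $i$. Choose $v_c\in\Z^d$ with $a_j\cdot v_c=0$ for $j\in C_c$ and $t_c=a_i\cdot v_c\neq0$. In \eqref{eq:T} replace $\chi_l$ by $\chi_l\prod_c\rho_c^{v_c(l)}$ and average over $\rho_1,\ldots,\rho_4\in\G$. The factors with $j\in C_c$ do not depend on $\rho_c$. Four applications of Cauchy--Schwarz therefore give
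$$|T_\ba(f_1,\ldots,f_k)|^{16}\leq\E_{\bchi\in\G^d}\ \E_{\rho_{c,0},\rho_{c,1}}\prod_{\omega\in\{0,1\}^4}\mathcal{C}^{|\omega|}f_i\Big(\bchi^{a_i}\prod_{c=1}^4\rho_{c,\omega_c}^{t_c}\Big).$$
The inner average is non-negative, and $\bchi^{a_i}$ is uniformly distributed on a subgroup of index $O(1)$. So at the cost of a constant we may replace $\bchi^{a_i}$ by a uniformly distributed $\chi\in\G$. The right side becomes
$$\E_{\sigma_1\in H_1}\cdots\E_{\sigma_4\in H_4}\E_\chi\,\Delta_{\sigma_1}\cdots\Delta_{\sigma_4}f_i(\chi),$$
where $H_c$ is the subgroup of $t_c$-th powers, of index at most $|t_c|$.

For any subgroup $H$ and any function $g$ we have $\E_{\sigma\in H}\E_\chi\Delta_\sigma g(\chi)=\E_\chi|\E_{\sigma\in H}g(\chi\sigma)|^2\geq0$. Hence, when one $\sigma_c$ is fixed, the average over the other variables is non-negative. We may thus enlarge the groups $H_c$ to $\G$ one at a time, losing a constant each time.
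\end{proof}

The second is a standard inequality of Brascamp--Lieb type.

\begin{lemma}\label{lem:BL}
Suppose that $|I|\leq p\rank(I)$ for all $I\subset\{1,\ldots,k\}$. Then
$$|T_\ba(f_1,\ldots,f_k)|\ll\prod_{j=1}^k\|f_j\|_p.$$
\end{lemma}
\begin{proof}
Call $B\subset\{1,\ldots,k\}$ independent if $\rank(B)=|B|$. By Edmonds' theorem \cite{Edmonds}, a vector $z\in[0,\infty)^k$ with $\sum_{j\in I}z_j\leq\rank(I)$ for all $I$ is a convex combination of indicator vectors of independent sets. Write $(1/p,\ldots,1/p)=\sum_B\theta_B\mathbf{1}_B$ in this way. H\"older's inequality gives
$$|T_\ba(f_1,\ldots,f_k)|\leq\prod_B\Big(\E_{\bchi\in\G^d}\prod_{j\in B}|f_j(\bchi^{a_j})|^p\Big)^{\theta_B}.$$
For independent $B$, the homomorphism $\bchi\mapsto(\bchi^{a_j})_{j\in B}$ has image of index $O(1)$ in $\G^B$. The average in brackets is therefore $O(\prod_{j\in B}\|f_j\|_p^p)$.
\end{proof}

\section{Gowers norms of Dirichlet $L$-functions}
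We treat the two sums in the approximate functional equation separately. In both cases the coefficients may be arbitrary.

\subsection{Dirichlet polynomials}
In this subsection $N$ is an integer with $1\leq N<q$, and
$$Y=1+N^2/q.$$
Let $E$ be the number of solutions of $n_1n_2\equiv n_3n_4\bmod q$ with $1\leq n_i\leq N$. By \eqref{eq:count},
\begin{equation}\label{eq:energy}
E\ll N^{2+\eps}Y.
\end{equation}

Call a set $\cP\subset\{1,\ldots,N\}^2$ \emph{injective} if the residues $m/n\bmod q$ with $(m,n)\in\cP$ are distinct. Let $\cX\subset G$ be the set of these residues, and let $(m(x),n(x))\in\cP$ be the pair representing $x\in\cX$. In the spirit of \cite{Gowers}, we say that $(x,y_1,y_2,y_3)\in G^4$ is a \emph{respected cube} if all eight points $xy^\omega$ lie in $\cX$ and
$$\prod_{\omega\in\{0,1\}^3}m(xy^\omega)^{(-1)^{|\omega|}}\equiv1\bmod q.$$

When $N$ is close to $q^{1/2}$, the set $\cX$ can have positive density in $G$, and it then contains about $q^4\approx N^8$ cubes. The next lemma shows that few of them are respected. The reason is that $m$ takes only $N$ values. A quadratic map with so small an image would have to respect many parallelograms, and \eqref{eq:energy} forbids this.

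\begin{lemma}\label{lem:cubes}
If $\cP$ is injective, the number $\cN$ of respected cubes satisfies $\cN\ll N^{8-1/24+\eps}$.
\end{lemma}
\begin{proof}
Put $w=N^2/q$. The four pairs representing the vertices of one face of a cube satisfy $m_1m_4n_2n_3\equiv m_2m_3n_1n_4\bmod q$. This face and one further vertex determine the cube. So \eqref{eq:count} gives
$$\cN\ll N^{6+\eps}(1+N^4/q)=N^{8+\eps}(N^{-2}+w).$$
This proves the lemma if $w\leq N^{-1/24}$. Assume from now on that $w>N^{-1/24}$.

For the rest of the proof we write $G$ additively, by means of a discrete logarithm. Let $\mathcal{A}\subset G$ be the image of $\{1,\ldots,N\}$, and let $\mu,\nu:\cX\to\mathcal{A}$ correspond to $m$ and $n$. Thus
$$\mu(x)-\nu(x)=x.$$
Any equation involving $\mu$ is understood to include the condition that all its arguments lie in $\cX$. Define
\begin{align*}
r(y)&=\#\{(a,a')\in\mathcal{A}^2:\ a-a'=y\},\\
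c(y)&=\#\{x:\ \mu(x+y)=\mu(x)\},\\
P(y)&=\#\{(v,v'):\ \mu(v+y)-\mu(v)=\mu(v'+y)-\mu(v')\}.
\end{align*}
We claim that
\begin{equation}\label{eq:three}
\sum_yr(y)^2=E,\qquad c(y)\leq Nr(y),\qquad\sum_yP(y)\leq E^2.
\end{equation}
The first statement is the definition of $E$. For the second, note that $\mu(x+y)=\mu(x)$ implies $\nu(x)-\nu(x+y)=y$, and that $x$ is determined by $\mu(x)$ and $\nu(x)$. For the third, the equation defining $P(y)$ implies the same equation for $\nu$. The values of $\mu$ at the four points thus form one of $E$ quadruples, and so do the values of $\nu$. Together they determine $v$, $v'$ and $y$.

Write $\mu_e(x)=\mu(x+e)-\mu(x)$. Then $\cN$ is the number of $(x,z,b,e)\in G^4$ with
\begin{equation}\label{eq:cube}
\mu_e(x+b)-\mu_e(x)=\mu_e(z+b)-\mu_e(z).
\end{equation}
Sort the solutions by the value of $(z,b,e,\mu(x))$, for which there are at most $q^3N$ possibilities. By Cauchy--Schwarz, there are at least $\cN^2/(q^3N)$ tuples $(x,x',z,b,e)$ such that $\mu(x)=\mu(x')$ and \eqref{eq:cube} holds for both $x$ and $x'$. Subtract the two equations, forget $z$, and put $y=x'-x$ and $s=x+b$. We obtain
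\begin{equation}\label{eq:N1}
\cN^2\leq q^4N\cN_1,
\end{equation}
where $\cN_1$ is the number of $(x,s,y,e)\in G^4$ with
\begin{equation}\label{eq:second}
\mu(x+y)=\mu(x),\qquad\mu_e(x+y)-\mu_e(x)=\mu_e(s+y)-\mu_e(s).
\end{equation}

Let $R=N^{1/3}$. By \eqref{eq:three}, the solutions of \eqref{eq:second} with $r(y)>R$ number at most
$$q^2\sum_{r(y)>R}c(y)\leq q^2NE/R.$$
Let $\cN_2$ be the number of solutions with $r(y)\leq R$. Sort these by $(s,y,e)$, apply Cauchy--Schwarz, and forget $s$. We find at least $\cN_2^2/q^4$ tuples $(x,x',y,e)$ with $r(y)\leq R$ and
$$\mu(x+y)=\mu(x),\qquad\mu(x'+y)=\mu(x'),\qquad\mu_e(x+y)-\mu_e(x)=\mu_e(x'+y)-\mu_e(x').$$
Put $v=x+e$ and $v'=x'+e$. In view of the first two equations, the third reads
$$\mu(v+y)-\mu(v)=\mu(v'+y)-\mu(v').$$
Since $(y,x,v,v')$ determines $(x,x',y,e)$, it follows from \eqref{eq:three} that
$$\frac{\cN_2^2}{q^4}\leq\sum_{r(y)\leq R}c(y)P(y)\leq NRE^2.$$

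Altogether $\cN_1\leq q^2E\big(N/R+(NR)^{1/2}\big)=2q^2EN^{2/3}$. Inserting this and \eqref{eq:energy} into \eqref{eq:N1} gives
$$\cN\ll q^3Y^{1/2}N^{11/6+\eps}=w^{-3}(1+w)^{1/2}N^{8-1/6+\eps}.$$
As $w>N^{-1/24}$, we have $w^{-3}(1+w)^{1/2}\ll N^{1/8}$, and the lemma follows.
\end{proof}

\begin{prop}\label{prop:direct}
Let $|b_n|\leq1$ and $D(\chi)=N^{-1/2}\sum_{n\leq N}b_n\chi(n)$. Then
$$\|D\|_{U^4}\ll Y^{1/2}N^{-1/3500}.$$
\end{prop}
\begin{proof}
For $\cP\subset\{1,\ldots,N\}^2$ and $\rho\in\G$, put
$$F^\cP_\rho(\chi)=\frac1N\sum_{(m,n)\in\cP}b_m\overline{b_n}\,\rho(m)\chi(m)\overline{\chi}(n),\qquad\tn{\cP}=\big(\E_\rho\|F_\rho^\cP\|_{U^3}^8\big)^{1/8}.$$
By the triangle inequality, $\tn{\cdot}$ is subadditive on disjoint unions. For the set of all pairs we have $F_\rho^\cP=\Delta_\rho D$, and so $\tn{\cP}=\|D\|_{U^4}^2$.

If $\cP$ is injective, then $\widehat{F^\cP_\rho}(x)=N^{-1}b_{m(x)}\overline{b_{n(x)}}\rho(m(x))$ on $\cX$, and it vanishes elsewhere. We insert this into \eqref{eq:selfdual} and average over $\rho$. Only respected cubes survive, so Lemma \ref{lem:cubes} gives
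\begin{equation}\label{eq:inj}
\tn{\cP}\ll N^{-1/192+\eps}.
\end{equation}

Let $K=N^{1/216}$. Let $\cP_1$ be the set of pairs with $\gcd(m,n)\leq K$, and let $\cP_2$ be its complement.

Fix $x\in G$ and consider the coprime pairs in $\{1,\ldots,N\}^2$ with $m\equiv xn\bmod q$. They lie on distinct rays from the origin, and the determinant of any two is a non-zero multiple of $q$. Order them by slope. Consecutive pairs span, together with the origin, non-overlapping triangles of area at least $q/2$ inside $[0,N]^2$. So there are at most $1+2N^2/q$ such pairs. Hence each residue is represented at most $2KY$ times in $\cP_1$, and $\cP_1$ is a disjoint union of at most $2KY$ injective sets. By \eqref{eq:inj},
$$\tn{\cP_1}\ll KYN^{-1/192+\eps}.$$

For $\cP_2$, Parseval's identity gives $\|F_\rho^{\cP_2}\|_2^2\leq N^{-2}E\ll N^\eps Y$ for every $\rho$. Distinct pairs representing the same residue have distinct values of $m$. Hence orthogonality in $\rho$ gives
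$$\E_\rho\|F_\rho^{\cP_2}\|_2^2\leq N^{-2}|\cP_2|\ll K^{-1}.$$
By Lemma \ref{lem:U3} we get $\tn{\cP_2}^8\leq\E_\rho\|F_\rho^{\cP_2}\|_2^8\ll N^\eps Y^3K^{-1}$.

Adding the two bounds, we obtain $\|D\|_{U^4}^2\ll YN^{-1/1728+\eps}$.
\end{proof}

\subsection{Dirichlet polynomials twisted by Gau{\ss} sums}
Let
$$u(\chi)=q^{-1/2}\sum_{a\in G}\chi(a)e^{2\pi ia/q}.$$
Then $|u(\chi)|\leq1$, with equality unless $\chi$ is principal.

\begin{lemma}\label{lem:weil}
Let $\sigma\in\G$ be non-principal and put $J=\Delta_\sigma u$. For $\rho\neq\rho'$ and any $x\in G$,
$$\E_\chi\,\Delta_\rho J(\chi)\,\overline{\Delta_{\rho'}J(\chi)}\,\chi(x)\ll q^{-1/2}.$$
\end{lemma}
\begin{proof}
The summand equals $J(\chi\rho)\overline{J(\chi\rho')}\,|J(\chi)|^2\chi(x)$. We have $|J|\leq1$, with equality for all but two characters. So the factor $|J(\chi)|^2$ can be removed with an error $O(1/q)$.

Opening both Gau{\ss} sums in $J$ gives
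$$J(\chi)=\frac{u(\sigma)}{q^{1/2}}\sum_{t\in G}\chi(t)\sigma(t)\overline{\sigma}(t-1).$$
By orthogonality,
$$\big|\E_\chi J(\chi\rho)\overline{J(\chi\rho')}\chi(x)\big|=\frac1q\Big|\sum_{t\in G}(\rho\overline{\rho'})(t)\,\overline{\sigma}(t-1)\,\sigma(xt-1)\Big|.$$
The character $\rho\overline{\rho'}$ is non-principal. If $x=1$, the sum over $t$ equals $-1$. Otherwise the three linear factors have distinct roots, and the sum is at most $2q^{1/2}$ in absolute value by Weil's bound \cite[Theorem 11.23]{IK}.
\end{proof}

\begin{prop}\label{prop:dual}
Let $1\leq M\leq q^{1/2}$ and $D(\chi)=\sum_{n\leq M}\beta_n\overline{\chi}(n)$ with $\beta_n\in\C$. Then
$$\|uD\|_{U^4}\ll(M^2/q)^{1/128}\|D\|_4.$$
\end{prop}
\begin{proof}
Normalize so that $\|D\|_4=1$, and put $f=uD$. Define
$$\alpha(\rho,\sigma)=\max_{x\in G}\big|\widehat{\Delta_\rho\Delta_\sigma f}(x)\big|,\qquad\lambda(\rho,\sigma)=\|\Delta_\rho\Delta_\sigma f\|_2^2.$$
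H\"older's inequality gives $\alpha(\rho,\sigma)\leq\|f\|_4^4\leq1$. By Lemma \ref{lem:U3},
$$\E_{\rho,\sigma}\lambda(\rho,\sigma)^2=\big\||f|^2\big\|_{U^3}^8\leq\big\||f|^2\big\|_2^8\leq1.$$
Consequently
\begin{equation}\label{eq:reduce}
\|f\|_{U^4}^{16}=\E_{\rho,\sigma}\|\Delta_\rho\Delta_\sigma f\|_{U^2}^4\leq\E_{\rho,\sigma}\,\lambda\alpha^2\leq\big(\E_{\rho,\sigma}\,\alpha\big)^{1/2}.
\end{equation}
The principal $\sigma$ contributes at most $1/(q-1)$ to $\E_{\rho,\sigma}\alpha$.

Fix a non-principal $\sigma$, and put $J=\Delta_\sigma u$ and $F=\Delta_\sigma D$. Then $\|F\|_2\leq1$, and $\widehat F$ is supported on a set $\cX\subset G$ with $|\cX|\leq M^2$. For each $\rho$ choose $x_\rho\in G$ and $c_\rho\in\C$ with $|c_\rho|=1$ such that
$$\alpha(\rho,\sigma)=\E_\chi\Psi_\rho(\chi)F(\chi\rho)\overline{F(\chi)},\qquad\text{where}\quad\Psi_\rho(\chi)=c_\rho\,\Delta_\rho J(\chi)\,\overline{\chi}(x_\rho).$$
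Expanding $F(\chi\rho)$ in its Fourier series, we get
$$\E_\rho\,\alpha(\rho,\sigma)=\sum_{x\in\cX}\E_\chi\,\widehat F(x)\chi(x)\overline{F(\chi)}\ \E_\rho\,\rho(x)\Psi_\rho(\chi).$$
Apply Cauchy--Schwarz in $(x,\chi)$, and then in $(\rho,\rho')$:
\begin{align*}
\big(\E_\rho\,\alpha(\rho,\sigma)\big)^2&\leq\sum_{x\in\cX}\E_\chi\big|\E_\rho\,\rho(x)\Psi_\rho(\chi)\big|^2=\E_{\rho,\rho'}\Big(\sum_{x\in\cX}(\rho\overline{\rho'})(x)\Big)\langle\Psi_\rho,\Psi_{\rho'}\rangle\\
&\leq|\cX|^{1/2}\big(\E_{\rho,\rho'}|\langle\Psi_\rho,\Psi_{\rho'}\rangle|^2\big)^{1/2}.
\end{align*}
The inner product is at most $1$ when $\rho=\rho'$. Otherwise it is $O(q^{-1/2})$ by Lemma \ref{lem:weil}, whatever the points $x_\rho$ are. So the last expression is $O(Mq^{-1/2})$.

It follows that $\E_{\rho,\sigma}\alpha\ll(M^2/q)^{1/4}$, and \eqref{eq:reduce} finishes the proof.
\end{proof}

\subsection{Central values}
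Proposition \ref{prop:dual} needs the dual sum to be shorter than $q^{1/2}$. Proposition \ref{prop:direct} still saves a power slightly beyond that length. We therefore use an unbalanced approximate functional equation.

\begin{proof}[Proof of Theorem \ref{thm:U4}]
Let $\gamma=10^{-4}$, $N_1=q^{1/2+\gamma}$ and $N_2=q^{1/2-\gamma}$. For non-principal $\chi$ with $\chi(-1)=(-1)^\kappa$, $\kappa\in\{0,1\}$, we have \cite[Theorem 5.3]{IK}
$$L(\chi)=\sum_{n\geq1}\frac{\chi(n)}{n^{1/2}}V_\kappa\Big(\frac n{N_1}\Big)+i^{-\kappa}u(\chi)\sum_{n\geq1}\frac{\overline{\chi}(n)}{n^{1/2}}V_\kappa\Big(\frac n{N_2}\Big),$$
where
$$V_\kappa(y)=\frac{1}{\Gamma(1/4+\kappa/2)}\int_{\pi y^2}^\infty t^{\kappa/2-3/4}e^{-t}\,dt.$$
Note that $0\leq V_\kappa\leq1$, that $V_\kappa(y)=1+O(y^{1/2})$, and that $V_\kappa(y)\ll e^{-y^2}$.

Let $A_\kappa$ and $B_\kappa$ be the two sums, truncated at $N_1q^{\gamma/5}$ and $N_2q^{\gamma/5}$ respectively. We regard them as functions on all of $\G$. Then
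$$L(\chi)-S_X(\chi)=\sum_{\kappa\in\{0,1\}}\frac{1+(-1)^\kappa\chi(-1)}{2}\Big(A_\kappa(\chi)-S_X(\chi)+i^{-\kappa}u(\chi)B_\kappa(\chi)\Big)+\mathcal{E}(\chi).$$
Here $\mathcal{E}(\chi)\ll q^{-1}$ for non-principal $\chi$, and $\mathcal{E}(\chi)\ll q^{1/4+\gamma}$ for principal $\chi$. The indicator function of a single character has $U^4$-norm $(q-1)^{-5/16}$, so $\|\mathcal{E}\|_{U^4}\ll q^{-1/16+\gamma}$. Multiplication by $(1\pm\chi(-1))/2$ does not increase the $U^4$-norm. It remains to bound $A_\kappa-S_X$ and $uB_\kappa$.

In $A_\kappa-S_X$, the terms with $n\leq X$ contribute $O(XN_1^{-1/2})=O(q^{-1/20})$ pointwise. Split the other terms into blocks $N/2<n\leq N$, where $N$ is a power of $2$ with $X<N\leq2q^{1/2+6\gamma/5}$. By Proposition \ref{prop:direct}, their total $U^4$-norm is
$$\ll\sum_N(1+Nq^{-1/2})N^{-1/3500}\ll X^{-1/3500}+q^{6\gamma/5-1/7000}.$$

Finally, Proposition \ref{prop:dual} with $M=q^{1/2-4\gamma/5}$, together with \eqref{eq:L4poly}, gives $\|uB_\kappa\|_{U^4}\ll q^{-\gamma/80+\eps}$. Both $1/7000-6\gamma/5$ and $\gamma/80$ exceed $10^{-6}$, which proves the theorem.
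\end{proof}

\section{Applications to toroidal moments and non-vanishing}
We now combine Theorem \ref{thm:U4} with the inequalities of Section 2. The twists $\psi_j$ act by translation on $\G$. They therefore change none of the norms involved, and all estimates are uniform in them.

\subsection{Toroidal moments}
\begin{proof}[Proof of Theorem \ref{thm:moment}]
We begin with the series \eqref{eq:main}. Since $\ba$ has finite complexity, no $a_j$ is zero and no two are proportional. So any non-trivial relation $\sum_je_ja_j=0$ with integers $e_j\geq0$ has $\sum_je_j\geq3$. Summing over the tuples $(n_j)$ that occur in \eqref{eq:main}, we get for $\sigma>1/3$
$$\sum(n_1\cdots n_k)^{-\sigma}=\prod_{\ell\text{ prime}}\big(1+O(\ell^{-3\sigma})\big)<\infty.$$
Thus \eqref{eq:main} converges absolutely. Taking $\sigma=5/14$, we see that the terms with $\max_jn_j>X$ contribute $O(X^{-1/7})$.

Let $H=\max_{j,l}|a_j(l)|$ and $X=q^{1/(5kH)}$. Put $L_j(\chi)=L(\psi_j\chi)$ and $S_j(\chi)=S_X(\psi_j\chi)$. By orthogonality, $T_\ba(S_1,\ldots,S_k)$ is the sum of $\prod_j\psi_j(n_j)n_j^{-1/2}$ over $n_1,\ldots,n_k\leq X$ such that $\prod_jn_j^{a_j(l)}\equiv1\bmod q$ for all $l$. Since $X^{kH}<q$, these congruences are equalities. Hence
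\begin{equation}\label{eq:diag}
T_\ba(S_1,\ldots,S_k)=\mathfrak{S}_\ba(\psi_1,\ldots,\psi_k)+O(X^{-1/7}).
\end{equation}

By multilinearity, $T_\ba(L_1,\ldots,L_k)-T_\ba(S_1,\ldots,S_k)$ is a sum of $k$ terms $T_\ba(g_1,\ldots,g_k)$. In the $i$-th term, $g_i=L_i-S_i$ and $g_j\in\{L_j,S_j\}$ for $j\neq i$. By \eqref{eq:L4poly} and \eqref{eq:L4} we have $\|g_j\|_4\ll q^\eps$ for all $j$. By Theorem \ref{thm:U4} we have $\|g_i\|_{U^4}\ll q^{-\delta_1}$ for some $\delta_1=\delta_1(\ba)>0$.

Let $p=\max_{I\neq\emptyset}|I|/\rank(I)$, so that $1\leq p<4$, and let $V=q^{\delta_1/k}$. For $j\neq i$ write $g_j=g_j'+g_j''$, where $g_j'=g_j\mathbf{1}_{|g_j|\leq V}$. Then
$$\|g_j''\|_p\leq V^{1-4/p}\|g_j\|_4^{4/p}\ll q^\eps V^{1-4/p}.$$
Expand $T_\ba(g_1,\ldots,g_k)$ accordingly. We apply Lemma \ref{lem:vN} to the term that contains no $g_j''$, and Lemma \ref{lem:BL} to all the other terms. This gives
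$$T_\ba(g_1,\ldots,g_k)\ll V^{k-1}q^{-\delta_1}+q^\eps V^{1-4/p}.$$
For small $\eps$ both terms are negative powers of $q$. Together with \eqref{eq:diag}, this proves the theorem.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:generic}]
For each $i$, the other $k-1\leq4(d-1)$ vectors can be divided into four classes of size at most $d-1$. By genericity, $a_i$ lies in the span of none of them. So the complexity is at most $3$. Also $\rank(I)=\min(|I|,d)$ and $|I|\leq k<4d$, so the condition on ranks holds.
\end{proof}

In \eqref{eq:5AP} we have $a_j=(1,j)$ for $0\leq j\leq4$. The first equation in \eqref{eq:main} then forces every $n_j$ to be $1$, which explains the main term.

\subsection{Non-vanishing}
Let $Z=q^{10^{-6}}$ and consider the mollifier
$$\mathcal{M}(\chi)=\sum_{m\leq Z}\frac{\mu(m)\chi(m)}{m^{1/2}}\,\frac{\log(Z/m)}{\log Z},$$
where $\mu$ now denotes the M\"obius function. We use the standard bound for the mollified second moment,
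\begin{equation}\label{eq:moll}
\E_\chi|L(\chi)\mathcal{M}(\chi)|^2\ll1.
\end{equation}
This holds for $Z=q^\theta$ with any fixed $0<\theta<1/2$; see \cite{IS,MV}. The computation is written out there for even primitive characters, and for odd ones only the gamma factor changes. The principal character contributes $O(Z/q)$.

\begin{lemma}\label{lem:moll}
We have $\|L\mathcal{M}-1\|_{U^4}\ll1/\log q$.
\end{lemma}
\begin{proof}
Let $X=q^{1/5}$. The coefficients of $\mathcal{M}$ have absolute values summing to at most $2Z^{1/2}$, and multiplication by $\chi(m)$ preserves the $U^4$-norm. So Theorem \ref{thm:U4} gives
$$\|(L-S_X)\mathcal{M}\|_{U^4}\leq2Z^{1/2}\|L-S_X\|_{U^4}\ll Z^{-1/2}.$$

Next write $S_X(\chi)\mathcal{M}(\chi)=\sum_{n\leq XZ}c_n\chi(n)n^{-1/2}$. We have $c_1=1$, and $c_n=\Lambda(n)/\log Z$ for $1<n\leq Z$. In general $|c_n|$ is at most the number of divisors of $n$. Hence $c_n\ll n^\eps/\log Z$ for all $n>1$. Since $2XZ<q^{1/2}$, Proposition \ref{prop:direct} applied to dyadic blocks gives
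$$\|S_X\mathcal{M}-1\|_{U^4}\ll\frac1{\log Z}\sum_{j\geq0}2^{j(\eps-1/3500)}\ll\frac1{\log q}.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:nonvan}]
Let $f_j$ be the indicator function of $\{\chi:L(\psi_j\chi)\neq0\}$, and put $F_j(\chi)=L(\psi_j\chi)\mathcal{M}(\psi_j\chi)$. Note that $F_j=F_jf_j$. For $0\leq i\leq k$ let
$$p_i=T_\ba(f_1,\ldots,f_i,1,\ldots,1).$$
Thus $p_0=1$, and $p_k$ is the proportion that we wish to bound from below.

Let $1\leq i\leq k$. By Lemmas \ref{lem:vN} and \ref{lem:moll},
$$T_\ba(f_1,\ldots,f_{i-1},F_i,1,\ldots,1)=p_{i-1}+O(1/\log q).$$
On the other hand, $\bchi^{a_i}$ is uniformly distributed on a subgroup of index $O(1)$. So Cauchy--Schwarz and \eqref{eq:moll} give
$$|T_\ba(f_1,\ldots,f_{i-1},F_i,1,\ldots,1)|^2\leq p_i\ \E_{\bchi\in\G^d}|F_i(\bchi^{a_i})|^2\ll p_i.$$
Therefore $p_{i-1}\ll p_i^{1/2}+1/\log q$. Induction on $i$ shows that $p_k\gg1$ once $q$ is large in terms of $\ba$.
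\end{proof}

\end{document}
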